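\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage{hyperref}
\usepackage[margin=30truemm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{setup}[thm]{Setup}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\git}{/\!\!/}
\newcommand{\sst}{\mathrm{ss}}

\title[Quasimaps of Lagrangian fibrations]{Quasimaps of Lagrangian fibrations and the Baily--Borel compactification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
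A Lagrangian fibration $X\to\PP^n$ of a compact hyperk\"ahler manifold defines a quasimap from $\PP^n$ to the Satake compactification of a moduli space of Abelian varieties. For every deformation class with $b_2\ge7$, we prove that the normalization of the GIT compactification of these quasimaps is a Baily--Borel compactification. For elliptic K3 surfaces, such an identification is due to Odaka and Oshima. We also show that all semistable limits are log canonical, and we characterize the limits that lie over the boundary. As a consequence, the K-semistable limits of the bases are again projective spaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper gives a geometric description of the Baily--Borel compactification of the period space of Lagrangian fibrations in arbitrary dimension.

\subsection{GIT and Baily--Borel compactifications}

A moduli space with a Torelli theorem of K3 type has a canonical projective compactification, constructed by Baily--Borel \cite{BB} from automorphic forms. The construction does not tell us what the boundary parametrizes. Geometric invariant theory (GIT) produces compactifications whose points do have a meaning, and it is a classical problem to compare the two. They are usually different. For sextic curves, quartic surfaces and cubic fourfolds, one passes from the GIT quotient of the space of equations to the Baily--Borel compactification only after nontrivial birational modifications \cite{Sha,Loo03,LO,ADL,Laz,Loo09}.

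Elliptic K3 surfaces behave better. Odaka--Oshima \cite[Section 7.2.1]{OO} proved that Miranda's GIT quotient of Weierstrass models \cite{Mir} is the Baily--Borel compactification. They use this to study collapsing Ricci-flat metrics.

\subsection{Moduli of Lagrangian fibrations}

In higher dimensions, elliptic K3 surfaces are replaced by Lagrangian fibrations $f\colon X\to\PP^n$ of compact hyperk\"ahler manifolds. Put $\ell=c_1(f^*\mathcal{O}(1))$. The class of the symplectic form in $\ell^\perp/\ell$ is a point of a type IV domain $D$ of dimension $b_2(X)-4$. We thus have a period space $M=\Gamma\backslash D$, where $\Gamma$ is the monodromy group, and its Baily--Borel compactification $\overline{M}$.

\begin{ques}\label{ques}
Does the theorem of Odaka--Oshima extend to Lagrangian fibrations? That is, is the Baily--Borel compactification a GIT moduli space of geometric objects on the base $\PP^n$? If so, which objects appear at the boundary?
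\end{ques}

There are two difficulties when $n\ge2$. First, Lagrangian fibrations have no Weierstrass form, so one cannot list the semistable limits. Second, $\PP^n$ has singular degenerations such as $\PP(1,1,4)$. These cannot be avoided in the moduli of log Calabi--Yau pairs $(\PP^2,\Delta)$, because GIT semistable pairs need not be log canonical \cite{Hac}.

\subsection{Main results and key idea: The symplectic volume}

The smooth fibers of $f$ are polarized Abelian varieties of a fixed type. Let $\cA$ be their moduli space, and embed the Satake compactification $\overline{\cA}$ into $\PP^r$ by Siegel modular forms $F_0,\ldots,F_r$ of some weight $k$. A symplectic form $\sigma$ identifies the Hodge line bundle of the fibers with $-K_{\PP^n}$. Evaluating the $F_i$ on the fibers, we get a vector
\[
q(X,f,\sigma)\in W:=H^0(\PP^n,-kK_{\PP^n})^{\oplus(r+1)}.
\]
This is a \emph{quasimap} to $\overline{\cA}$: it defines the moduli map of $f$, but we do not cancel the common factors of its components. For Calabi--Yau fibrations over curves, this way of recording the moduli map is due to Hashizume--Hattori \cite{HH}.

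Fix a deformation class of Lagrangian fibrations. Let $Z^\circ\subset\PP(W)$ be the set of all points $[q(X,f,\sigma)]$ coming from this class, and let $Z$ be its Zariski closure. The group $G:=\mathrm{PGL}_{n+1}$ acts on $W$ and preserves $Z$.

\begin{thm}[{$=$ Theorems \ref{thm-finite} and \ref{thm-normalization}}]\label{main-i}
Suppose that $b_2\ge7$. Then all points of $Z^\circ$ are GIT stable, and sending a fibration to its quasimap defines a finite surjective morphism
\[
\Phi\colon\overline{M}\longrightarrow Z^{\sst}\git G.
\]
The pullback of $\mathcal{O}(1)$ is the $nk$-th power of the Hodge line bundle.

Moreover, there is a group $\widetilde{\Gamma}\subset\mathrm{Aut}(D)$, containing the image of $\Gamma$ with finite index, such that the normalization of $Z^{\sst}\git G$ is the Baily--Borel compactification of $\widetilde{\Gamma}\backslash D$.
\end{thm}

A quasimap $q$ has a base ideal $\mathfrak{a}_q$, and we regard $(\PP^n,\mathfrak{a}_q^{1/k})$ as a log Calabi--Yau pair. We call $q$ log canonical (lc) or Kawamata log terminal (klt) if this pair is so. We call $q$ \emph{degenerate} if it maps $\PP^n$ into the boundary of $\overline{\cA}$.

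\begin{thm}[{$=$ Theorems \ref{thm-lc} and \ref{thm-interior}}]\label{main-ii}
Suppose that $b_2\ge7$, and let $[q]\in Z$ and $0<c<1$. Then the following are equivalent.
\begin{enumerate}
\item $q$ is GIT semistable.
\item $q$ is lc.
\item The log Fano pair $(\PP^n,\mathfrak{a}_q^{c/k})$ is K-semistable.
\end{enumerate}
Furthermore, $[q]\in Z^\circ$ if and only if $q$ is klt and not degenerate. The boundary $\overline{M}\setminus M$ is exactly the preimage under $\Phi$ of the remaining semistable points.
\end{thm}

Theorems \ref{main-i} and \ref{main-ii} answer Question \ref{ques}, up to normalization, for every deformation class with $b_2\ge7$. This includes all known hyperk\"ahler manifolds, and the proofs use no classification. They also show that singular degenerations of the base are never needed.

\begin{cor}[{cf.~Corollary \ref{cor-base}}]
Suppose that $b_2\ge 7$. In a one-parameter degeneration of Lagrangian fibrations, equip the base with $c/k$ times a general member of the linear system of $q$, where $0<c<1$ is rational. Then the underlying variety of any K-semistable limit is $\PP^n$.
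\end{cor}

For the intermediate Jacobian fibrations of cubic fourfolds, $\widetilde{\Gamma}\backslash D$ is the usual period space of cubic fourfolds (Corollary \ref{cor-cubic}).

\begin{ex}
Let $n=1$ and $k=12$. For a K3 surface $y^2=4x^3-g_2x-g_3$, we may take $q=(g_2^3,g_3^2)$. The degree of the $j$-map drops when additive fibers appear, but $q$ always has degree $24$. The Weierstrass model is a K3 surface with canonical singularities exactly when $q$ vanishes to order less than $12$ at every point and $g_2^3\ne27g_3^2$. These are the two conditions in the last part of Theorem \ref{main-ii}.
\end{ex}

Let us outline the proof. A $G$-invariant polynomial evaluated at $q(X,f,\sigma)$ is a modular form on $D$, and it is holomorphic along the boundary by Koecher's principle. The point is to show that these forms have no common zero there. For this, we observe that the symplectic volume of $X$ is an integral over the base which depends only on $q$:
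\[
\int_X(\sigma\bar\sigma)^n=\int_{\PP^n}h(q)\ \ge\ \mathrm{const}\cdot\int_{\PP^n}|q|^{-2/k}.
\]
The left hand side does not see the coordinates on $\PP^n$. Hence no point of the orbit of $q$ is close to the origin unless the volume is large. This bounds the Petersson norms of our modular forms from below, uniformly on $M$. At a common zero on the boundary, these norms would tend to zero.

The same identity is used twice more. It shows that $q$ remembers the Hodge metric, which gives the group $\widetilde{\Gamma}$. It also shows that $\int|q|^{-2/k}$ grows only logarithmically along a semistable degeneration, which makes the limit lc. We never have to construct a degeneration of $X$.

\subsection{Related works}

The closest earlier result is the case $n=1$ in \cite{OO}, where no normalization is needed. In that case, Nagano--Ueda \cite{NU} described the ring of modular forms by invariant theory.

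Fujino \cite{Fuj} expressed the moduli part of the canonical bundle formula through automorphic forms. Hashizume--Hattori \cite{HH} combined it with the discriminant into a quasimap of constant degree, and constructed K-moduli spaces of log Fano quasimaps from $\PP^1$. Hattori--Maeda \cite{HM} used such moduli spaces to interpolate between the GIT and the Baily--Borel compactifications for rational elliptic surfaces. Theorem \ref{main-ii} says that for Lagrangian fibrations the K-semistable locus does not change with the weight $c$.

That log canonicity implies GIT semistability is well known (cf.~\cite{Hac}), and the new implication in Theorem \ref{main-ii} is the converse. The use of vectors of minimal length in Proposition \ref{prop-lower} goes back to Kempf--Ness \cite{KN}.

We include the condition that the base is $\PP^n$ in the definition of a Lagrangian fibration. It holds when $X$ is projective and the base is smooth by Hwang \cite{Hwa}, and the preprint \cite{OAI} proves it for normal projective bases. For the existence of Lagrangian fibrations, see the proof of the hyperk\"ahler SYZ conjecture by Engel--Mauri \cite{EM}. We do not use these three results.

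\subsection{Structure of the paper}

Section \ref{sec-pre} recalls the periods of Lagrangian fibrations and the boundary behavior of Hodge metrics. In Section \ref{sec-qmaps}, we discuss stability of quasimaps, construct $q(X,f,\sigma)$ and prove the volume identity. In Section \ref{sec-compare}, we prove Theorems \ref{main-i} and \ref{main-ii} and give the applications.

\section{Preliminaries}\label{sec-pre}

The base field is $\CC$.

\subsection*{Notations and conventions}
\begin{enumerate}
\item A \emph{hyperk\"ahler manifold} is a simply connected compact K\"ahler manifold $X$ such that $H^0(X,\Omega^2_X)$ is spanned by a symplectic form. It need not be projective. We write $(\cdot,\cdot)$ for the Beauville--Bogomolov--Fujiki form.
\item If $\dim X=2n$, a \emph{Lagrangian fibration} is a surjective holomorphic map $f\colon X\to\PP^n$ with connected Lagrangian fibers.
\item For a form $\theta$ of top holomorphic degree $d$, we put $|\theta|^2:=i^{d^2}\theta\wedge\bar\theta$.
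\item The letters $C$ and $N$ denote positive constants that may change from line to line.
\end{enumerate}

\subsection{Periods of Lagrangian fibrations}

\begin{setup}\label{setup}
Fix a Lagrangian fibration $f_0\colon X_0\to\PP^n$. We put $\Lambda:=H^2(X_0,\mathbb{Z})$ and $\ell:=c_1(f_0^*\mathcal{O}(1))$. Let $\widehat{\Omega}$ be the connected component of
\[
\{\sigma\in\Lambda_\CC\mid(\sigma,\sigma)=(\sigma,\ell)=0,\ (\sigma,\bar\sigma)>0\}
\]
that contains the symplectic forms of $X_0$. The lattice $T:=\ell^\perp/(\QQ\ell\cap\Lambda)$ has signature $(2,b_2-4)$. Let $\widehat{D}\subset T_\CC$ be the image of $\widehat{\Omega}$, and put $D:=\widehat{D}/\CC^*$. The fibers of $\widehat{\Omega}\to\widehat{D}$ are the lines $\sigma+\CC\ell$.

Consider the connected component of the Teichm\"uller space that contains $X_0$. Let $\cT$ be the set of pairs $(X,\sigma)$ such that $X$ is a point of this component, $\sigma$ is a symplectic form on $X$ with class in $\widehat{\Omega}$, and the line bundle $L$ with $c_1(L)=\ell$ is semiample. Let $\Gamma\subset O(T)$ be the image of the group of mapping classes that preserve this component, $\ell$ and $\widehat{\Omega}$. We put $M:=\Gamma\backslash D$.
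\end{setup}

By the deformation class of $f_0$, we mean the fibrations parametrized by $\cT$. We need the following known results.

\begin{thm}\label{thm-known}
In Setup \ref{setup}, the following hold.
\begin{enumerate}
\item The period map $\cT\to\widehat{\Omega}$ is a surjective local isomorphism, and its fiber over a very general point is a single point. In particular, $\cT$ is connected.
\item For every $(X,\sigma)\in\cT$, the system $|L|$ defines a Lagrangian fibration $f\colon X\to\PP^n$. Locally on $\cT$, these fibrations form a holomorphic family.
\item Let $\omega_{\mathrm{FS}}\in c_1(\mathcal{O}(1))$ be a Fubini--Study form. For every $t\in\CC$, the form $\sigma+tf^*\omega_{\mathrm{FS}}$ is holomorphic symplectic for a unique complex structure on the manifold underlying $X$. This structure is K\"ahler, $f$ remains a Lagrangian fibration, and the fibers keep their complex structures.
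\item The smooth fibers $X_b$ are torsors under Abelian varieties. The image of $H^2(X,\QQ)\to H^2(X_b,\QQ)$ is spanned by a primitive polarization, whose type is constant on $\cT$.
\item $\Gamma$ has finite index in $O(T)$.
\end{enumerate}
\end{thm}

\begin{proof}
Item (1) is the global Torelli theorem for the semiample Teichm\"uller space, due to Soldatenkov--Verbitsky \cite{SV}. By Matsushita \cite[Theorem 1.2, Lemma 3.4 and Claim 3.2]{Mat}, the locus where $|L|$ defines a Lagrangian fibration over $\PP^n$ is open, and it contains every point of its closure at which $L$ is nef. Hence this locus is all of $\cT$. The proof of \cite[Lemma 3.4]{Mat} also shows that sections of $L$ extend to nearby fibers, so (2) holds. Item (3) describes the degenerate twistor deformation of \cite{Ver15}; see \cite[Section 2.3]{SV}. For (4), see \cite{Wie}.

The full monodromy group has finite index in $O(\Lambda)$ by \cite{Ver13,BL}. The stabilizer of $\ell$ in $O(\Lambda_\QQ)$ surjects onto $O(T_\QQ)$, and surjective homomorphisms of algebraic groups over $\QQ$ send arithmetic subgroups to arithmetic subgroups. This gives (5).
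\end{proof}

\subsection{Hodge metrics near the boundary}

Let $\cA$ be the coarse moduli space of polarized Abelian $n$-folds of the type in Theorem \ref{thm-known} (4). Let $Y$ be either $\cA$ or $M$. It carries a Hodge $\QQ$-line bundle $\lambda$ with a Hermitian metric. Over $[E]\in\cA$, the fiber is $H^0(E,K_E)$ and $\|\eta\|^2=\int_E|\eta|^2$. Over $[\sigma]\in M$, the fiber is $\CC\sigma$ and $\|\sigma\|^2=(\sigma,\bar\sigma)$.

By \cite{BB}, the compactification $\overline{Y}$ is a normal projective variety, and $\lambda$ extends to an ample $\QQ$-line bundle on it. We write $\partial Y:=\overline{Y}\setminus Y$. The next lemma is standard.

\begin{lem}\label{lem-metric}
Let $y\in\partial Y$, and let $s$ be a local generator at $y$ of a positive power of $\lambda$. Put $\rho:=\max_j|g_j|$, where the $g_j$ are local generators of the ideal of $\partial Y$.
\begin{enumerate}
\item $\|s\|(y')\to\infty$ as $y'\in Y$ tends to $y$.
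\item $\|s\|\le C(1+|\log\rho|)^N$ near $y$. In particular, $\|s\|(y_t)\le C|\log|t||^N$ for small $t\ne0$ along any holomorphic arc with $y_0=y$ and $y_t\in Y$ for $t\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
Pass to a neat subgroup of finite index and take a smooth toroidal compactification \cite{AMRT}. It is proper and surjective over $\overline{Y}$, so we may work near one of its boundary points. Choose coordinates there in which the boundary is $\{z_1\cdots z_l=0\}$.

The pullback of $\lambda$ is the canonical extension \cite[Proposition 3.4]{Mum}. It is generated by the standard frame on a tube domain model with coordinate $\tau$. Up to a constant, the squared norm of this frame is $p(\mathrm{Im}\,\tau)$. Here $p$ is the determinant on the cone of positive matrices if $Y=\cA$, and the Lorentzian form on the positive cone if $Y=M$. We have
\[
\mathrm{Im}\,\tau=\beta(z)+\sum_{i=1}^l(-\log|z_i|)\,\nu_i,
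\]
where $\beta$ is continuous at $z=0$ and the $\nu_i$ are nonzero elements of the closed cone. After rescaling the $z_i$, the point $\beta(0)$ lies in the open cone.

For $\beta$ near $\beta(0)$ and $\nu$ in the closed cone, we have $p(\beta+\nu)\ge C^{-1}(1+|\nu|)$. This gives (1). Since $p$ is a polynomial and $\rho\le C|z_1\cdots z_l|$, we also get (2).
\end{proof}

\subsection{The cone over the Satake compactification}

We fix $k\ge2$ such that $\lambda^{\otimes k}$ is a very ample line bundle on $\overline{\cA}$. A basis $F_0,\ldots,F_r$ of its sections embeds $\overline{\cA}$ into $\PP^r$. For $[E]\in\cA$ and $0\ne\eta\in H^0(E,K_E)$, we put
\[
F(E,\eta):=\bigl(F_0(E)/\eta^{\otimes k},\ldots,F_r(E)/\eta^{\otimes k}\bigr)\in\CC^{r+1}.
\]
These vectors form the punctured affine cone over $\cA$. We define a function $h$ on this cone by
\[
h(F(E,\eta)):=\|\eta\|^2.
\]
It satisfies $h(aw)=|a|^{-2/k}h(w)$ for $a\in\CC^*$. Thus
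\begin{equation}\label{eq-H}
H:=h(w)\,|w|^{2/k}=\Bigl(\sum_i\|F_i\|^2\Bigr)^{1/k}
\end{equation}
is a positive continuous function on $\cA$.

\begin{lem}\label{lem-h}
The function $h$ has the following properties.
\begin{enumerate}
\item $|w|^{-2/k}\le C\,h(w)$.
\item Let $R$ be a homogeneous polynomial of degree $d$ vanishing on $\partial\cA$. For every $\epsilon>0$, there is a constant $C$ such that
\[
h(w)\le C\,|w|^{-2/k}\bigl(|w|^d/|R(w)|\bigr)^{\epsilon}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Near a boundary point, $H^{k/2}$ is comparable to the norm of a local generator of $\lambda^{\otimes k}$. By Lemma \ref{lem-metric} (1) and the compactness of $\overline{\cA}$, the function $H$ has a positive lower bound, which is (1). Near the boundary, we have $H\le C\rho^{-\epsilon}$ by Lemma \ref{lem-metric} (2), and $|R(w)|/|w|^d\le C\rho$. Away from the boundary, both $H$ and $|R(w)|/|w|^d$ are bounded. This gives (2).
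\end{proof}

\section{Quasimaps from projective space}\label{sec-qmaps}

In this section, we make no assumption on $b_2$.

\subsection{Definitions and stability}

Recall that $W=H^0(\PP^n,-kK_{\PP^n})^{\oplus(r+1)}$ is a representation of $G=\mathrm{PGL}_{n+1}$. Given a local frame $\theta$ of $K_{\PP^n}$, we write an element of $W$ as $q=w\,\theta^{-k}$, where $w$ is a holomorphic map to $\CC^{r+1}$.

\begin{defn}[Quasimap]
A nonzero $q\in W$ is a \emph{quasimap} if $w$ takes values in the affine cone over $\overline{\cA}$. This is a closed condition on $\PP(W)$. The \emph{base ideal} $\mathfrak{a}_q$ is generated by the components of $w$. We call $q$ \emph{degenerate} if the rational map $\PP^n\dashrightarrow\overline{\cA}$ that it defines has image in $\partial\cA$. We set
\[
|q|^{-2/k}:=|w|^{-2/k}|\theta|^2,\qquad h(q):=h(w)|\theta|^2,
\]
the latter only when $q$ is not degenerate.
\end{defn}

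These two densities are defined almost everywhere and do not depend on $\theta$. Hence their total masses are constant on $G$-orbits.

For a divisorial valuation $v$ over $\PP^n$, let $A(v)$ be its log discrepancy. Let $S(v)$ be the expected vanishing order of $-K_{\PP^n}$ along $v$.

\begin{defn}[Singularities and K-semistability]
A quasimap $q$ is \emph{lc} (resp.~\emph{klt}) if $v(\mathfrak{a}_q)\le kA(v)$ (resp.~$<kA(v)$) for all $v$. For $0<c<1$, the pair $(\PP^n,\mathfrak{a}_q^{c/k})$ is \emph{K-semistable} if
\[
A(v)-\frac{c}{k}\,v(\mathfrak{a}_q)\ge(1-c)S(v)\quad\text{for all }v.
\]
\end{defn}

The last condition is the valuative criterion of Fujita and Li \cite{Fjt,Li}, with an ideal in place of a boundary divisor. Computing on a log resolution, we see that $q$ is klt if and only if $\int_{\PP^n}|q|^{-2/k}<\infty$. Likewise, $q$ is lc if and only if $|w|^{-2c/k}$ is locally integrable for all $0<c<1$.

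\begin{lem}\label{lem-stability}
Let $q$ be a quasimap and $0<c<1$.
\begin{enumerate}
\item If $q$ is lc, then $(\PP^n,\mathfrak{a}_q^{c/k})$ is K-semistable.
\item If $(\PP^n,\mathfrak{a}_q^{c/k})$ is K-semistable, then $q$ is GIT semistable.
\item If $q$ is klt, then $q$ is GIT stable.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\PP^n$ is K-semistable, $A(v)\ge S(v)$ for all $v$. This implies (1).

Suppose that $q$ is not GIT stable. We view its components as forms of degree $(n+1)k$. By the Hilbert--Mumford criterion \cite{GIT}, there are coordinates $x_0,\ldots,x_n$ and integers $a_0\le\cdots\le a_n$, with sum zero and $a_0<0$, such that $\sum a_im_i\ge0$ for each monomial $x^m$ occurring in $q$. If $q$ is not GIT semistable, we may take all these inequalities to be strict.

Let $v$ be the monomial valuation with $v(x_i/x_0)=a_i-a_0$. Then
\[
A(v)=S(v)=\sum_i(a_i-a_0)=-(n+1)a_0,
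\]
and
\[
v\bigl(x^m/x_0^{(n+1)k}\bigr)=\sum_ia_im_i+kA(v).
\]
Thus $v(\mathfrak{a}_q)\ge kA(v)$, which proves (3). If $q$ is not GIT semistable, then $v(\mathfrak{a}_q)>kA(v)$, and $v$ violates K-semistability. This proves (2).
\end{proof}

\subsection{The quasimap of a Lagrangian fibration}

The following is a higher-dimensional form of the construction in \cite{HH}.

\begin{defn}\label{defn-q}
Let $(X,\sigma)\in\cT$, and let $f\colon X\to\PP^n$ be its fibration, which is unique up to $G$. Let $U\subset\PP^n$ be the locus over which $f$ is smooth. For $b\in U$ and a local frame $\theta$ of $K_{\PP^n}$, define $\eta_b\in H^0(X_b,K_{X_b})$ by the equation $\sigma^n=\eta_b\wedge f^*\theta$ along $X_b$. We put
\[
q(X,f,\sigma):=w\,\theta^{-k},\qquad w(b):=F(X_b,\eta_b).
\]
\end{defn}

If $\theta$ is multiplied by a unit $u$, then $\eta_b$ is multiplied by $u^{-1}$ and $w$ by $u^k$. So $q(X,f,\sigma)$ is a well-defined holomorphic section over $U$. In the same way,
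\begin{equation}\label{eq-scale}
q(X,f,a\sigma)=a^{-nk}\,q(X,f,\sigma)\qquad(a\in\CC^*).
\end{equation}

\begin{prop}\label{prop-q}
The section $q=q(X,f,\sigma)$ extends to a non-degenerate quasimap on $\PP^n$. There is a constant $\kappa>0$, depending only on the deformation class, such that
\begin{equation}\label{eq-volume}
\int_{\PP^n}h(q)=\kappa\,(\sigma,\bar\sigma)^n.
\end{equation}
In particular, $q$ is klt and GIT stable.
\end{prop}

\begin{proof}
By Hartogs' theorem, it suffices to extend $w$ over a general point of each divisorial component of $\PP^n\setminus U$. Take a small polydisc around such a point, in which this component is $\{z=0\}$.

Fix a K\"ahler form $\omega$ on $X$. Up to a constant, the pointwise norms satisfy $|\sigma^n|_\omega=|\eta_b|_\omega\,|f^*\theta|_\omega$. The left hand side is bounded from below and $|f^*\theta|_\omega$ is bounded from above. Since all smooth fibers have the same volume, we get $h(w(b))=\|\eta_b\|^2\ge C^{-1}$.

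By Borel's extension theorem \cite{Bor}, the moduli map extends to a holomorphic map from the polydisc to $\overline{\cA}$. Here one first extracts a root of $z$ to obtain a level structure. Since our point of $\{z=0\}$ is general, either it is mapped into $\cA$, or the pullback of $\rho$ is comparable to a power of $|z|$ near it. By Lemma \ref{lem-metric} (2) and \eqref{eq-H}, we obtain
\[
|w(b)|^{2/k}=H(X_b)/\|\eta_b\|^2\le C|\log|z||^N.
\]
A holomorphic function with this growth extends across $\{z=0\}$. Hence $q\in W$, and it is a non-degenerate quasimap by construction.

By Fubini's theorem, we have
\[
\int_{\PP^n}h(q)=\int_U\|\eta_b\|^2|\theta|^2=\int_X|\sigma^n|^2.
\]
Now \eqref{eq-volume} is the Fujiki relation. The last assertion follows from Lemma \ref{lem-h} (1) and Lemma \ref{lem-stability} (3).
\end{proof}

The degree of the moduli map $\PP^n\dashrightarrow\overline{\cA}$ may jump as $X$ varies. The quasimap does not notice this.

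\begin{lem}\label{lem-family}
The quasimap $q(X,f,\sigma)$ has the following properties.
\begin{enumerate}
\item It varies holomorphically in holomorphic families of triples $(X,f,\sigma)$.
\item It is constant along the deformation in Theorem \ref{thm-known} (3).
\end{enumerate}
\end{lem}

\begin{proof}
(1) Shrinking the parameter space, we find a small ball in $\PP^n$ over which all members of the family are smooth. Over this ball, $w$ is holomorphic jointly in $b$ and in the parameter. In affine coordinates with the standard frame $\theta$, it is a polynomial in $b$ of degree at most $(n+1)k$. Its coefficients are determined by finitely many derivatives at the center of the ball, so they are holomorphic in the parameter.

(2) The polarized fibers do not change, so we only have to check that $\eta_b$ does not change. Take a basis of $T^{1,0}_b\PP^n$ on which $\theta$ has value $1$. Lift it to smooth complex vector fields $v_1,\ldots,v_n$ along $X_b$. Up to a universal constant,
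\[
\eta_b=(\iota_{v_1}\sigma)|_{X_b}\wedge\cdots\wedge(\iota_{v_n}\sigma)|_{X_b}.
\]
The one-forms on the right do not depend on the lifts, because $\sigma|_{X_b}=0$. We may thus use the same lifts for all $t$. Since $(\iota_{v_i}f^*\omega_{\mathrm{FS}})|_{X_b}=0$, the assertion follows.
\end{proof}

\section{Comparison of the two compactifications}\label{sec-compare}

From now on, we assume that $b_2\ge7$, so that $\dim M\ge3$. Let $Z^\circ\subset\PP(W)$ be the $G$-invariant set of all points $[q(X,f,\sigma)]$ with $(X,\sigma)\in\cT$. Let $Z$ be its Zariski closure with the reduced structure. We denote the quotient map by $\pi\colon\PP(W)^{\sst}\to\PP(W)^{\sst}\git G$.

\subsection{Construction of the morphism}

\begin{lem}\label{lem-modular}
Let $P\in\CC[W]^G$ be homogeneous of degree $e$. Then there is a $\Gamma$-invariant holomorphic function $\Theta_P$ on $\widehat{D}$, homogeneous of degree $-nke$, such that $\Theta_P(\sigma)=P(q(X,f,\sigma))$ for all $(X,\sigma)\in\cT$.
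\end{lem}

\begin{proof}
By Theorem \ref{thm-known} (2) and Lemma \ref{lem-family} (1), $P(q(X,f,\sigma))$ is a holomorphic function on $\cT$. By Theorem \ref{thm-known} (1), the period map has local sections near every point of $\widehat{\Omega}$, and two local sections agree on a dense subset of their common domain. Hence the function descends to $\widehat{\Omega}$. It is constant on the lines $\sigma+\CC\ell$ by Lemma \ref{lem-family} (2), so it descends to $\widehat{D}$. A mapping class sends $(X,f,\sigma)$ to an isomorphic triple, which gives the $\Gamma$-invariance. The homogeneity follows from \eqref{eq-scale}.
\end{proof}

Take a sufficiently divisible $e$ and a basis $P_1,\ldots,P_s$ of the invariants of degree $e$. Then $\lambda^{\otimes nke}$ is a line bundle on $\overline{M}$, the common zero set of the $P_j$ is the null cone, and the $P_j$ embed $\PP(W)^{\sst}\git G$ into $\PP^{s-1}$.

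We regard $\Theta_j:=\Theta_{P_j}$ as a section of $\lambda^{\otimes nke}$ over $M$. The variety $\overline{M}$ is normal and $\dim\partial M\le1$. Therefore $\Theta_j$ extends to a section over $\overline{M}$. This is Koecher's principle, and it is the reason for our assumption on $b_2$. If $y\in M$ is the period of $(X,\sigma)$ and $q=q(X,f,\sigma)$, then
\begin{equation}\label{eq-petersson}
\|\Theta_j\|(y)=|P_j(q)|\,(\sigma,\bar\sigma)^{nke/2}.
\end{equation}

The next proposition is the main estimate of this paper.

\begin{prop}\label{prop-lower}
The function $\max_j\|\Theta_j\|$ has a positive lower bound on $M$.
\end{prop}

\begin{proof}
Fix a norm $\|\cdot\|_W$ on $W$. Call $q\in W$ \emph{minimal} if $\|q\|_W\le\|gq\|_W$ for all $g\in G$. The minimal vectors form a closed cone. The orbit closure of a nonzero minimal vector does not contain the origin, so some $P_j$ is nonzero on it. By the compactness of the unit sphere,
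\begin{equation}\label{eq-minimal}
\|q\|_W^e\le C\max_j|P_j(q)|\quad\text{for every minimal }q.
\end{equation}

Let $(X,\sigma)\in\cT$. The orbit of $q=q(X,f,\sigma)$ is closed in $W$ by Proposition \ref{prop-q}. Composing $f$ with an element of $G$, we may assume that $q$ is minimal. On a fixed coordinate ball of $\PP^n$, we have $|w|\le C\|q\|_W$. Hence Lemma \ref{lem-h} (1) and \eqref{eq-volume} give
\[
\|q\|_W^{-2/k}\le C\int_{\PP^n}|q|^{-2/k}\le C\int_{\PP^n}h(q)\le C\,(\sigma,\bar\sigma)^n,
\]
where the constants do not depend on $(X,\sigma)$. Thus $\|q\|_W\,(\sigma,\bar\sigma)^{nk/2}\ge C^{-1}$. We conclude by \eqref{eq-petersson} and \eqref{eq-minimal}.
\end{proof}

\begin{thm}\label{thm-finite}
The sections $\Theta_1,\ldots,\Theta_s$ have no common zero on $\overline{M}$. They define a finite surjective morphism $\Phi\colon\overline{M}\to Z^{\sst}\git G$ such that $\Phi^*\mathcal{O}(e)\cong\lambda^{\otimes nke}$. All points of $Z^\circ$ are stable, and $Z^\circ=\pi^{-1}(\Phi(M))$.
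\end{thm}

\begin{proof}
There is no common zero in $M$ by Proposition \ref{prop-lower}. Suppose that all $\Theta_j$ vanish at $y\in\partial M$. Take a holomorphic arc with $y_0=y$ and $y_t\in M$ for $t\ne0$. Near $y$, each $\Theta_j$ is the product of a local generator of $\lambda^{\otimes nke}$ and a holomorphic function vanishing at $y$. By Lemma \ref{lem-metric} (2),
\[
\|\Theta_j\|(y_t)\le C|t|\,|\log|t||^N\longrightarrow0.
\]
This contradicts Proposition \ref{prop-lower}.

We thus get a morphism $\Phi\colon\overline{M}\to\PP^{s-1}$, which is finite because $\lambda$ is ample. It sends the period of $(X,\sigma)$ to $\pi[q(X,f,\sigma)]$. In particular, its image lies in $\PP(W)^{\sst}\git G$.

The points of $Z^\circ$ are stable by Proposition \ref{prop-q}, and a fiber of $\pi$ through a stable point is a single orbit. Hence $Z^\circ=\pi^{-1}(\Phi(M))$. The quotient $Z^{\sst}\git G$ is the closed subvariety $\pi(Z^{\sst})$. It contains $\Phi(M)$ as a dense subset, so it equals $\Phi(\overline{M})$.
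\end{proof}

We will repeatedly use the following consequence of Theorem \ref{thm-finite} and \eqref{eq-scale}. If $q\in W$ is semistable and $\pi[q]=\Phi(y)$ with $y\in M$, then $q=q(X,f,\sigma)$ for a triple whose period is $y$. In this situation, \eqref{eq-volume} and \eqref{eq-petersson} give
\begin{equation}\label{eq-key}
\|\Theta_j\|(y)=|P_j(q)|\left(\frac1\kappa\int_{\PP^n}h(q)\right)^{ke/2}.
\end{equation}

\subsection{The normalization of the quotient}

Let $\varphi\colon D\to Z^{\sst}\git G$ be the composition of $D\to M$ and $\Phi$. We set
\[
\widetilde{\Gamma}:=\{\gamma\in\mathrm{Aut}(D)\mid\varphi\circ\gamma=\varphi\}.
\]

\begin{thm}\label{thm-normalization}
The group $\widetilde{\Gamma}$ contains the image of $\Gamma$ with finite index. The Baily--Borel compactification of $\widetilde{\Gamma}\backslash D$ is the normalization of $Z^{\sst}\git G$.
\end{thm}

\begin{proof}
The group $\widetilde{\Gamma}$ is closed in $\mathrm{Aut}(D)$, and its orbits are discrete since $\Phi$ is finite. Hence it is a discrete group, and a very general point of $D$ has trivial stabilizer. The orbit of such a point consists of finitely many $\Gamma$-orbits. This proves the first assertion.

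Take a normal subgroup $\Gamma_1\subset\widetilde{\Gamma}$ of finite index contained in the image of $\Gamma$. The Baily--Borel compactification of $\widetilde{\Gamma}\backslash D$ is the quotient of that of $\Gamma_1\backslash D$ by $\widetilde{\Gamma}/\Gamma_1$. It is normal, and $\Phi$ induces a finite surjective morphism from it to $Z^{\sst}\git G$. It remains to show that this morphism is birational. In other words, we have to show that $\widetilde{\Gamma}$ acts transitively on a general fiber of $\varphi$.

Let $x$ and $x'$ lie in a general fiber. Then $\varphi$ is a local isomorphism at both points. Hence there is a biholomorphism $\gamma$ from a small ball $V\ni x$ onto a neighborhood of $x'$ such that $\gamma(x)=x'$ and $\varphi\circ\gamma=\varphi$. Choose $j$ such that $\Theta_j$ has no zero on $V$. Extracting a root, we lift $\gamma$ to a $\CC^*$-equivariant holomorphic map $\widehat{\gamma}\colon\widehat{V}\to\widehat{D}$ on the cone over $V$ such that $\Theta_j\circ\widehat{\gamma}=\Theta_j$.

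Let $\sigma\in\widehat{V}$, and let $q$ and $q'$ be quasimaps with periods $\sigma$ and $\widehat{\gamma}\sigma$. Since $\pi[q]=\pi[q']$, we have $q'=\zeta\,gq$ for some $g\in G$ and $\zeta\in\CC^*$. The equality $P_j(q')=P_j(q)\ne0$ shows that $|\zeta|=1$. Thus $h(q)$ and $h(q')$ have the same mass, and \eqref{eq-volume} gives
\[
(\widehat{\gamma}\sigma,\overline{\widehat{\gamma}\sigma})=(\sigma,\bar\sigma).
\]
The function $(\widehat{\gamma}\sigma,\overline{\widehat{\gamma}\tau})-(\sigma,\bar\tau)$ on $\widehat{V}\times\widehat{V}$ is holomorphic in $\sigma$, antiholomorphic in $\tau$, and zero on the diagonal. Therefore
\begin{equation}\label{eq-polarize}
(\widehat{\gamma}\sigma,\overline{\widehat{\gamma}\tau})=(\sigma,\bar\tau)\quad\text{for all }\sigma,\tau\in\widehat{V}.
\end{equation}

Choose a basis $\{\tau_i\}$ of $T_\CC$ inside $\widehat{V}$. By \eqref{eq-polarize}, the vectors $\widehat{\gamma}\tau_i$ have the same nondegenerate Hermitian Gram matrix as the $\tau_i$. So they form a basis, and the linear map $\tau_i\mapsto\widehat{\gamma}\tau_i$ preserves the Hermitian form. By \eqref{eq-polarize} again, this linear map agrees with $\widehat{\gamma}$ on $\widehat{V}$.

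It sends an open subset of the irreducible quadric $\{(\sigma,\sigma)=0\}$ into the quadric, so it preserves the quadric. Since it sends $x$ to $x'$, it preserves the component $D$. Thus $\gamma$ extends to an automorphism of $D$. By the identity theorem, $\varphi\circ\gamma=\varphi$ on all of $D$, that is, $\gamma\in\widetilde{\Gamma}$.
\end{proof}

\subsection{Quasimaps at the boundary}

\begin{thm}\label{thm-lc}
Let $[q]\in Z$ and $0<c<1$. Then $q$ is GIT semistable if and only if $q$ is lc, and this holds if and only if $(\PP^n,\mathfrak{a}_q^{c/k})$ is K-semistable.
\end{thm}

\begin{proof}
By Lemma \ref{lem-stability}, it is enough to show that a GIT semistable $q$ is lc.

The set $Z^\circ$ is constructible by Theorem \ref{thm-finite}, and it is dense in $Z$. Hence there is a holomorphic arc $q_t$ in $W$ such that $q_0=q$ and $[q_t]\in Z^\circ$ for $t\ne0$. The base change of $\Phi$ by the arc $\pi[q_t]$ is finite over the disc, and each fiber over $t\ne0$ contains a point of $M$. After shrinking the disc, some branch of this base change lies in $M$ over the whole punctured disc. Reparametrizing, we get a holomorphic arc $y_t$ in $\overline{M}$ such that $\Phi(y_t)=\pi[q_t]$, and $y_t\in M$ for $t\ne0$.

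Choose $j$ with $P_j(q)\ne0$. Since $\Theta_j$ is holomorphic on $\overline{M}$, Lemma \ref{lem-metric} (2) gives $\|\Theta_j\|(y_t)\le C|\log|t||^N$. By \eqref{eq-key} and Lemma \ref{lem-h} (1),
\begin{equation}\label{eq-log}
\int_{\PP^n}|q_t|^{-2/k}\le C|\log|t||^N.
\end{equation}

On a coordinate ball, write $q_t=w_t\,\theta^{-k}$. We have $|w_t|\le|w_0|+C|t|$. Take $t=\epsilon>0$ in \eqref{eq-log} and restrict the integral to the set $\{|w_0|\le\epsilon\}$, on which $|w_\epsilon|\le C\epsilon$. We obtain
\[
\mathrm{vol}\{|w_0|\le\epsilon\}\le C\epsilon^{2/k}|\log\epsilon|^N
\]
for all small $\epsilon$. Summing over $\epsilon=2^{-i}$, we see that $|w_0|^{-2c'/k}$ is integrable for every $0<c'<1$. Thus $q$ is lc.
\end{proof}

To characterize the interior, we use the following theorem of Demailly--Koll\'ar \cite[Main Theorem 0.2]{DK}. Suppose that plurisubharmonic functions $\psi_i$ converge to $\psi$ in $L^1_{\mathrm{loc}}$, and that $e^{-2a\psi}$ is locally integrable for some $a>1$. Then $e^{-2\psi_i}$ converges to $e^{-2\psi}$ in $L^1_{\mathrm{loc}}$.

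\begin{thm}\label{thm-interior}
Let $[q]\in Z^{\sst}$ and $y\in\overline{M}$ satisfy $\pi[q]=\Phi(y)$. Then the following are equivalent.
\begin{enumerate}
\item $y\in M$.
\item $[q]\in Z^\circ$.
\item $q$ is klt and not degenerate.
\end{enumerate}
In particular, $Z^\circ$ is the set of all klt non-degenerate quasimaps in $Z$.
\end{thm}

\begin{proof}
Theorem \ref{thm-finite} gives (1)$\Rightarrow$(2), and Proposition \ref{prop-q} gives (2)$\Rightarrow$(3).

Assume (3), and take $y_i\in M$ converging to $y$. The point $q$ is stable by Lemma \ref{lem-stability}, and $\pi$ is an open map on the stable locus. Hence there are $q_i\in W$ converging to $q$ such that $\pi[q_i]=\Phi(y_i)$ for large $i$.

Since $q$ is not degenerate, there is a homogeneous polynomial $R$ vanishing on $\partial\cA$ such that $R(q)$ is not identically zero. On a coordinate ball, write $q_i=w_i\theta^{-k}$ and $q=w\theta^{-k}$. For $\epsilon>0$, put
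\[
\psi_i:=\frac1k\log|w_i|+\frac{\epsilon}{2}\log|R(w_i)|,\qquad
\psi:=\frac1k\log|w|+\frac{\epsilon}{2}\log|R(w)|.
\]
Then $\psi_i\to\psi$ in $L^1_{\mathrm{loc}}$. As $q$ is klt, a log resolution shows that $e^{-2(1+\epsilon)\psi}$ is locally integrable when $\epsilon$ is small. We fix such an $\epsilon$.

The $w_i$ are uniformly bounded, so $h(w_i)\le Ce^{-2\psi_i}$ by Lemma \ref{lem-h} (2). By the theorem of Demailly--Koll\'ar, the masses $\int_{\PP^n}h(q_i)$ are bounded. By \eqref{eq-key}, the sequence $\|\Theta_j\|(y_i)$ is bounded for every $j$. Some $\Theta_j$ is a local generator of $\lambda^{\otimes nke}$ at $y$ by Theorem \ref{thm-finite}. Hence $y\notin\partial M$ by Lemma \ref{lem-metric} (1), and (1) holds.

The last assertion follows because klt quasimaps are stable and $\Phi$ is surjective.
\end{proof}

\subsection{Applications}

We first consider degenerations of the base. Let $0\in B$ be a smooth pointed curve, and let $B\setminus\{0\}\to Z$ be a morphism with image in $Z^\circ$. We apply semistable reduction in GIT. After a finite base change, shrinking $B$, and acting by a morphism $B\setminus\{0\}\to G$, we get a family $[q_t]\in Z^{\sst}$ over all of $B$. Fix a general $a\in\CC^{r+1}$, and let $\Delta_t\in|-kK_{\PP^n}|$ be the divisor of the linear combination $a\cdot q_t$.

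\begin{cor}\label{cor-base}
The pair $(\PP^n,\frac1k\Delta_t)$ is an lc log Calabi--Yau pair for all $t$ near $0$, including $t=0$.

Let $0<c<1$ be rational. Consider any $\QQ$-Gorenstein family of log Fano pairs over a neighborhood of $0$ that agrees with $(\PP^n,\frac ck\Delta_t)$ away from $0$. If its central fiber $(Y,\Delta_Y)$ is K-semistable, then $Y\cong\PP^n$.
\end{cor}

\begin{proof}
The quasimap $q_0$ is lc by Theorem \ref{thm-lc}. By Bertini's theorem on a log resolution of $\mathfrak{a}_{q_0}$, the pair $(\PP^n,\frac1k\Delta_0)$ is lc. So are the nearby pairs, by semicontinuity of the lc threshold. As in Lemma \ref{lem-stability} (1), the pair $(\PP^n,\frac{c'}k\Delta_0)$ is K-semistable for every rational $c'\in[0,1)$.

By Blum--Xu \cite[Theorem 1.1]{BX}, the two K-semistable limits $(Y,\Delta_Y)$ and $(\PP^n,\frac ck\Delta_0)$ degenerate by special test configurations to a common K-semistable pair. Consider the test configuration of $\PP^n$ obtained in this way, with its polarization fixed. Its Donaldson--Futaki invariant with respect to the boundary $\frac{c'}k\Delta_0$ is an affine function of $c'$, which is nonnegative on $[0,1)$. It vanishes at $c'=c$, because the central fiber is K-semistable. Hence it also vanishes at $c'=0$.

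Since $\PP^n$ is K-polystable, the common degeneration has underlying variety $\PP^n$. Thus $Y$ is a small deformation of $\PP^n$, and $Y\cong\PP^n$ by rigidity.
\end{proof}

Next, we determine $\widetilde{\Gamma}$ in an example. For a general cubic fourfold $Y$, Laza--Sacc\`a--Voisin \cite{LSV} constructed a hyperk\"ahler manifold $J(Y)$ with $b_2=24$ and a Lagrangian fibration $J(Y)\to|\mathcal{O}_Y(1)|\cong\PP^5$. Over the smooth hyperplane sections, it is the family of principally polarized intermediate Jacobians. Its symplectic form is the image of a generator of $H^{3,1}(Y)$ under an algebraic correspondence \cite[Section 1]{LSV}. Let $D_{\mathrm{cub}}$ and $\Gamma_{\mathrm{cub}}$ be the period domain and the monodromy group of cubic fourfolds.

\begin{cor}\label{cor-cubic}
For this deformation class, the normalization of $Z^{\sst}\git\mathrm{PGL}_6$ is the Baily--Borel compactification of $\Gamma_{\mathrm{cub}}\backslash D_{\mathrm{cub}}$.
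\end{cor}

\begin{proof}
By the Torelli theorem \cite{Voi}, the moduli space of smooth cubic fourfolds is open in $\Gamma_{\mathrm{cub}}\backslash D_{\mathrm{cub}}$. Spreading out, we get families of cubics $Y_b$ and of fibrations $J(Y_b)$ over a connected finite \'etale cover $B$ of a small dense Zariski open subset. On the universal cover $\widetilde{B}$, we have period maps $\alpha\colon\widetilde{B}\to D_{\mathrm{cub}}$ and $\beta\colon\widetilde{B}\to D$. The map $\alpha$ is a covering of the preimage $D^\circ\subset D_{\mathrm{cub}}$ of that open subset.

For very general $b$, the Hodge structure $H^4_{\mathrm{prim}}(Y_b,\QQ)$ is irreducible of rank $22$. The correspondence maps it isomorphically onto the transcendental part of $H^2(J(Y_b),\QQ)$, and hence onto $T_\QQ$. There are only countably many rational linear maps. By the identity theorem, a single isomorphism $\psi$ satisfies $\psi\circ\alpha=\beta$ on all of $\widetilde{B}$. It matches the two quadrics, so it is a rational similitude, and it identifies $D_{\mathrm{cub}}$ with $D$.

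Isomorphic cubics have the same intermediate Jacobian fibration, so their quasimaps lie in the same $G$-orbit of $\PP(W)$. Conversely, the quasimap determines the moduli map $\PP^5\dashrightarrow\overline{\cA}$. The only prime divisor that this map sends to $\partial\cA$ is the dual hypersurface of $Y_b$, around which the monodromy is a nontrivial transvection. By biduality, the quasimap determines $Y_b$.

Thus two points of $D^\circ$ have the same image under $\varphi$ if and only if they lie in the same $\Gamma_{\mathrm{cub}}$-orbit. It follows that the image of $\Gamma_{\mathrm{cub}}$ in $\mathrm{Aut}(D)$ is contained in $\widetilde{\Gamma}$. Looking at the orbit of a very general point, we see that the two groups are equal. We conclude by Theorem \ref{thm-normalization}.
\end{proof}

\begin{rem}
For $n\ge2$, we do not know whether $Z^{\sst}\git G$ is itself normal. We also leave open the cases $b_2=5$ and $b_2=6$, for which no example of a hyperk\"ahler manifold is known. Proposition \ref{prop-lower} remains valid there. What is missing is that the forms $\Theta_j$ are holomorphic along the boundary components of codimension one.
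\end{rem}

\end{document}
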